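\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{question}[Th]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\err}{\operatorname{err}}

\begin{document}

\title{\bf Quasiisometries between pinched Hadamard manifolds are close to bilipschitz maps: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
We give a short proof of Xie's theorem that a quasiisometry between universal covers of compact negatively curved manifolds of dimension $\ne4$ is within bounded distance of a bilipschitz homeomorphism. The geometric part of the proof is reduced to averaging one function along geodesics. The argument needs no compact quotients and also covers dimension $4$.}

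\medskip
\noindent{\small{\bf Mathematics Subject Classification (2020).} 53C20, 20F65, 30C65.}

\medskip
\noindent{\small{\bf Key words.} Quasiisometry, bilipschitz, Hadamard manifold, Busemann function.}

\section{Introduction}\label{s1}

The quasiconformal extension theorem of Tukia and V\"ais\"al\"a \cite{TV} can be read as a statement about real hyperbolic space: a bounded perturbation turns any of its quasiisometries into a bilipschitz homeomorphism. Xie \cite{X} proved the same for quasiisometries between universal covers of compact negatively curved manifolds of dimension $\ne4$. Lukyanenko \cite{L} later treated a class of spaces with self-similar tilings, again in dimension $\neq 4$. This class includes the noncompact rank one symmetric spaces.

Our purpose is to give a simpler proof of Xie's theorem. Call a complete simply connected Riemannian manifold a \emph{pinched Hadamard manifold} if its sectional curvature lies between two negative constants. The universal cover of a compact negatively curved manifold is of this kind, so Xie's theorem is contained in the following.

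\begin{Th}\label{main}
For every quasiisometry $f:H_1\to H_2$ between pinched Hadamard manifolds there is a bilipschitz homeomorphism $G:H_1\to H_2$ with $\sup_x d(f(x),G(x))<\infty$.
\end{Th}

There is no restriction on the dimension. Hence the application given in \cite{X} now includes the complex hyperbolic plane, which is excluded in \cite{X} and \cite{L}.

\begin{Cor}\label{ch}
Let $n\ge2$. A homeomorphism of the unit sphere of $\C^n$ that is quasisymmetric in the Carnot metric is the boundary map of a bilipschitz, and thus quasiconformal, homeomorphism of the complex hyperbolic space $B^n_\C$.
\end{Cor}

As in the earlier papers, there are two steps. The first replaces $f$ by a homeomorphism $F$ such that $F$ and $F^{-1}$ are uniformly continuous. Following \cite{TV} and \cite{X}, we let $F$ carry the geodesics ending at a fixed ideal point to the corresponding geodesics of $H_2$. The issue is where on its geodesic to put $F(x)$. In \cite{X} it is an extreme point of the projection of a topological sphere at infinity. Controlling this point takes eighteen lemmas on angles, projections and visual metrics. We prescribe the value of a Busemann function at $F(x)$ instead, by a formula which is visibly Lipschitz in $x$ and increases at a definite rate along each geodesic. A single estimate then gives the uniform continuity of both $F$ and $F^{-1}$. No metric on the ideal boundary is used. The formula comes from the averaging device used to construct orbit equivalences of geodesic flows, see Gromov \cite{G}; such averages occur already in Fuller \cite{F}.

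The second step glues local bilipschitz approximations of $F$, one color at a time. This method is due to Tukia and V\"ais\"al\"a \cite[Sections 3 and 7]{TV2}, and we only shorten its execution. We use balls around a net instead of fundamental domains, and we choose an induction hypothesis that needs no list of constants and no separate proof of injectivity. In dimension $4$ we approximate in a $3$-dimensional factor. This idea is known in the real hyperbolic case; see the account of \cite{TV} in \cite[Section 3.1]{L}.

Like the earlier proofs, ours relies on Sullivan's theory of Lipschitz structures. We quote only its two basic results, Theorems \ref{approx} and \ref{deform}. The first gives no control of constants, and the second concerns maps close to the identity in a Euclidean ball. The passage from these to a globally bilipschitz map is carried out in full.

Section \ref{s2} collects the facts we use. The map $F$ is defined in Section \ref{s3}, studied in Section \ref{s4}, and made bilipschitz in Section \ref{s5}. Section \ref{s6} contains two questions.

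\section{Preliminaries}\label{s2}

\noindent{\bf Maps}

We write $B(a,r)$ for an open ball, $N_r(Z)$ for the open $r$-neighborhood of a set $Z$, and $d(f,g)$ for the supremum of $d(f(x),g(x))$ over the common domain of $f$ and $g$. A map $f:X\to Y$ is an \emph{$(L,A)$-quasiisometry}, where $L\ge1$ and $A\ge 0$, if its image is $A$-dense and
$$d(x,y)/L-A\le d(f(x),f(y))\le L\,d(x,y)+A\qquad(x,y\in X).$$
A map that satisfies these inequalities with $A=0$ is an \emph{$L$-bilipschitz embedding}. A family of embeddings is \emph{uniformly bilipschitz} if one $L$ serves for all its members.

\medskip
\noindent{\bf Pinched Hadamard manifolds}

Theorem \ref{main} is unaffected by rescaling, so we assume that all sectional curvatures lie in $[-\lambda^2,-1]$. Let $H$ be such a manifold, of dimension $n$. Identify each tangent space isometrically with $\R^n$. By Rauch comparison, for each $R$ there is $\Lambda=\Lambda(R)\ge1$ such that for all $a\in H$,
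\begin{equation}\label{exp}
|v-w|\le d(\exp_av,\exp_aw)\le\Lambda|v-w|\qquad(|v|,|w|\le R).
\end{equation}

Two distinct points $\xi,\eta$ of the ideal boundary $\partial H$ are joined by a unique geodesic line $\xi\eta$. We use the stability of quasigeodesics in the following form \cite[Chapter III.H]{BH}. A quasiisometry $f:H_1\to H_2$ induces a bijection $\xi\mapsto\xi'$ from $\partial H_1$ to $\partial H_2$, with $f(x)\to\xi'$ as $x\to\xi$. Moreover, there is a constant $C$ such that $d(f(x),\xi'\eta')\le C$ whenever $x\in\xi\eta$.

\medskip
\noindent{\bf Vertical lines and height}

Fix $p\in\partial H$ and call the geodesic lines ending at $p$ \emph{vertical}. Let $\ell_x$ be the vertical line through $x$. Parametrize it as $t\mapsto x_t$, with unit speed towards $p$ and $x_0=x$. The \emph{height} $h$ is the negative of a Busemann function of $p$. It is $1$-Lipschitz, and $h(x_t)=h(x)+t$.

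By \cite[Sections 2 and 3]{HI}, $h$ is $C^2$ and its gradient flow $\varphi_t(x)=x_t$ is $C^1$. This flow permutes the level sets of $h$ and preserves their unit normal field. For $v$ tangent to a level set and $t\ge0$, it satisfies
$$e^{-\lambda t}|v|\le|d\varphi_t(v)|\le e^{-t}|v|.$$
Consequently
\begin{gather}
d(x_t,y_t)\le d(x,y),\qquad d(x_{-t},y_{-t})\le e^{\lambda t}d(x,y)\qquad(t\ge0),\label{flow}\\
d(x_t,\ell_y)\le Re^{R-t}\qquad\text{if } d(x,y)\le R\le t.\label{decay}
\end{gather}
To see \eqref{decay}, slide the segment $xy$ vertically into the level set through $x_t$. Every point rises by at least $t-R$, so we get a path from $x_t$ to $\ell_y$ of length at most $Re^{R-t}$.

Call a function $\sigma:H\to\R$ \emph{heightlike} if, for some $L,T>0$, it is $L$-Lipschitz and $\sigma(x_t)-\sigma(x)\ge t/T$ for all $x\in H$ and $t\ge0$. Thus $h$ is heightlike with $L=T=1$. A heightlike function satisfies
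\begin{equation}\label{split}
d(x,y)\le(1+LT)\,d(x,\ell_y)+T\,|\sigma(x)-\sigma(y)|.
\end{equation}
Indeed, if $z$ is the point of $\ell_y$ nearest to $x$, then
$d(z,y)\le T|\sigma(z)-\sigma(y)|\le LT\,d(x,z)+T|\sigma(x)-\sigma(y)|$.

\medskip
\noindent{\bf Sullivan's theorems}

Both results below come from \cite{S}. Detailed proofs are in \cite{TV2}, in Sections 4 and 3 respectively.

\begin{Th}[Approximation]\label{approx}
A homeomorphism between $C^1$ Riemannian manifolds without boundary, of dimension $\ne4$, is a limit of locally bilipschitz homeomorphisms, uniformly on compact sets.
\end{Th}

\begin{Th}[Deformation]\label{deform}
Let $n\ge 1$ and $E\subset U\subset D\subset\R^n$, with $E$ compact, $U$ open and $D$ an open ball. For each $\epsilon>0$ there is $\delta>0$ with the following property. Every $M$-bilipschitz embedding $k:U\to\R^n$ with $d(k,\id)\le\delta$ agrees on $E$ with an $M'$-bilipschitz embedding $\hat k:D\to\R^n$ such that $d(\hat k,\id)\le\epsilon$. Here $\delta$ does not depend on $M$, and $M'$ depends only on $M,E,U,D,\epsilon$.
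\end{Th}

\section{Constructing the map $F$}\label{s3}

Let $f:H_1\to H_2$ be an $(L,A)$-quasiisometry. Fix $p\in\partial H_1$. Vertical lines and heights are taken with respect to $p$ in $H_1$ and with respect to $p'$ in $H_2$. The rule $\ell=\xi p\mapsto\ell'=\xi'p'$ is a bijection between the two sets of vertical lines, and $f(\ell)$ stays within distance $C$ of $\ell'$.

\begin{Le}\label{tau}
There is a heightlike function $\tau:H_1\to\R$ such that $\tau-h\circ f$ is bounded.
\end{Le}

\begin{proof}
We first make $h\circ f$ Lipschitz by McShane's formula
$$u(x)=\inf_{y\in H_1}\big[h(f(y))+L\,d(x,y)\big].$$
Since $h(f(y))\ge h(f(x))-L\,d(x,y)-A$, we have $h\circ f-A\le u\le h\circ f$, and $u$ is $L$-Lipschitz.

The points $f(x)$ and $f(x_t)$ are within $C$ of one vertical line, and $h$ is isometric on that line. So, with $T=L(2A+4C+1)$,
$$|u(x_t)-u(x)|\ge d(f(x_t),f(x))-4C-A\ge1\qquad(t\ge T).$$
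The difference $u(x_t)-u(x)$ is continuous in $t$. It tends to $+\infty$ as $t\to\infty$, because $f(x_t)$ tends to $p'$ within distance $C$ of a vertical line. Therefore $u(x_T)-u(x)\ge1$ for every $x$. Now set
$$\tau(x)=\frac1T\int_0^Tu(x_s)\,ds.$$
Then $|\tau-u|\le LT$, the function $\tau$ is $L$-Lipschitz by \eqref{flow}, and
\[
\frac{d}{dt}\,\tau(x_t)=\frac{u(x_{t+T})-u(x_t)}{T}\ge\frac1T.\qedhere
\]
\end{proof}

Define
$$F(x)=\text{the point of $(\ell_x)'$ at height $\tau(x)$}.$$
Since $\tau$ maps each vertical line bijectively onto $\R$, the map $F:H_1\to H_2$ is a bijection. By \eqref{split} with $\sigma=h$,
$$d(f(x),F(x))\le2C+|h(f(x))-\tau(x)|.$$
Hence $d(f,F)<\infty$. In particular, $F$ and $F^{-1}$ are quasiisometries.

\section{$F$ and $F^{-1}$ are uniformly continuous}\label{s4}

\begin{Prop}\label{uc}
Each of the maps $\Phi=F$ and $\Phi=F^{-1}$ is uniformly continuous.
\end{Prop}

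\begin{proof}
In both cases $\Phi$ maps vertical lines onto vertical lines. Since $\tau$ increases along vertical lines at a rate between $1/T$ and $L\le T$, raising a point by $t\ge0$ raises its image under $\Phi$ by at least $t/T$. Since $\Phi$ is a quasiisometry, there is $R$ such that points at distance $\le1$ have images at distance $\le R$.

Let $t\ge RT$ and $d(x,y)\le e^{-\lambda t}$. By \eqref{flow}, $d(x_{-t},y_{-t})\le1$, so $d(\Phi(x_{-t}),\Phi(y_{-t}))\le R$. The point $\Phi(x)$ lies at least $t/T$ above $\Phi(x_{-t})$, so \eqref{decay} gives
$$d(\Phi(x),\ell_{\Phi(y)})\le Re^{R-t/T}.$$
Apply \eqref{split} in the target of $\Phi$, with $\sigma=h$ if $\Phi=F$ and $\sigma=\tau$ if $\Phi=F^{-1}$. Then $\sigma\circ\Phi$ equals $\tau$ or $h$, and so is $L$-Lipschitz. We obtain
$$d(\Phi(x),\Phi(y))\le(1+LT)Re^{R-t/T}+LTe^{-\lambda t},$$
and the right side tends to $0$ as $t\to\infty$.
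\end{proof}

Thus $F$ is a homeomorphism, and $H_1$, $H_2$ have the same dimension $n$. The next lemma is the only place where the value of $n$ matters.

\begin{Le}\label{limit}
$F$ is a limit of locally bilipschitz homeomorphisms, uniformly on compact sets.
\end{Le}

\begin{proof}
For $n\ne4$ this is Theorem \ref{approx}. Let $n=4$, and let $\Sigma_i\subset H_i$ be the level set $\{h=0\}$. The map $(z,t)\mapsto z_t$ is a $C^1$ diffeomorphism $\Sigma_i\times\R\to H_i$. In these coordinates
$$F=(\psi\times\id)\circ P,\qquad P(z,t)=(z,\tau(z_t)),$$
where $\psi:\Sigma_1\to\Sigma_2$ is a homeomorphism because $F$ is one. The function $\tau(z_t)$ is locally Lipschitz in $(z,t)$ and increases in $t$ at rate at least $1/T$. So $P$ is a locally bilipschitz homeomorphism. It remains to apply Theorem \ref{approx}, in dimension $3$, to $\psi$.
\end{proof}

\section{Modifying $F$}\label{s5}

For a map $g$ from a subset of $H_1$ to $H_2$, put
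$$\err(g)=d(F^{-1}\circ g,\id).$$
We shall construct a bilipschitz embedding of all of $H_1$ with small error.

\medskip
\noindent{\bf Two lemmas on balls}

\begin{Le}\label{local}
For each $\epsilon>0$ there is a uniformly bilipschitz family of embeddings $g_a:\overline B(a,5)\to H_2$, $a\in H_1$, with $\err(g_a)\le\epsilon$.
\end{Le}

\begin{proof}
The maps
$$F_a=\exp_{F(a)}^{-1}\circ F\circ\exp_a:\overline B(0,5)\to\R^n$$
are uniformly bounded because $F$ is a quasiisometry. They are equicontinuous by Proposition \ref{uc} and \eqref{exp}. Let $0<\eta<1$. By the Arzel\`a--Ascoli theorem, some finite subfamily is $\eta$-dense in $\{F_a\}$. By Lemma \ref{limit}, each member of this subfamily is within $\eta$ of a bilipschitz embedding, since an injective locally bilipschitz map of a compact space is bilipschitz. So every $F_a$ is within $2\eta$ of a map $\gamma_a$ taken from one finite set of bilipschitz embeddings.

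By \eqref{exp}, the maps $g_a=\exp_{F(a)}\circ\gamma_a\circ\exp_a^{-1}$ are uniformly bilipschitz, and $d(g_a,F)\le2\Lambda\eta$ with $\Lambda$ independent of $a$ and $\eta$. As $F^{-1}$ is uniformly continuous, a small enough $\eta$ gives $\err(g_a)\le\epsilon$ for all $a$.
\end{proof}

\begin{Le}\label{extend}
For all $r,\epsilon\in(0,1]$ there is $\delta\in(0,\epsilon]$ with the following property. Let $a\in H_1$ and $Z\subset B(a,3)$. Every $M$-bilipschitz embedding $k:N_r(Z)\to H_1$ with $d(k,\id)\le\delta$ agrees on $Z$ with an $M'$-bilipschitz embedding $\hat k:B(a,3)\to H_1$ such that $d(\hat k,\id)\le\epsilon$. Here $M'$ depends only on $M,r,\epsilon,n,\lambda$.
\end{Le}

\begin{proof}
All these maps have domain and image in $B(a,5)$. Conjugate by $\exp_a$ and divide $r$ and $\epsilon$ by $\Lambda(5)$. By \eqref{exp}, it then suffices to prove the statement in $\R^n$ with $a=0$.

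Fix a tiling of $\R^n$ by closed cubes of diameter $r/2$. Let $E$ be the union of the cubes that meet $Z$, and let $U=N_{r/2}(E)$. Then
$$Z\subset E\subset U\subset N_r(Z)\subset B(0,4).$$
Only finitely many pairs $(E,U)$ occur as $Z$ varies. Apply Theorem \ref{deform} to each of them with $D=B(0,4)$, and take the least $\delta$ and the greatest $M'$.
\end{proof}

\noindent{\bf Gluing}

Let $S\subset H_1$ be a maximal set of points at mutual distance $\ge1$, so that $N_1(S)=H_1$. By \eqref{exp} there is an integer $m$ such that no ball of radius $5$ contains more than $m$ points of $S$. Coloring the points of $S$ one after another, we obtain a partition $S=S_1\cup\dots\cup S_m$ in which distinct points of the same $S_j$ are at distance $\ge5$. For $0\le j\le m$ put
$$\rho_j=2-j/m,\qquad V_j=N_{\rho_j}(S_1\cup\dots\cup S_j).$$
Then $V_0=\emptyset$ and $V_m=H_1$.

\begin{Prop}\label{glue}
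For each $j\in\{0,\dots,m\}$ and each $\epsilon\in(0,1/4]$ there is a bilipschitz embedding $G:V_j\to H_2$ with $\err(G)\le\epsilon$.
\end{Prop}

\begin{proof}
We use induction on $j$, the case $j=0$ being vacuous. Let $j\ge1$ and $r=1/m$. Let $\delta\le\epsilon/2$ be given by Lemma \ref{extend} for $r$ and $\epsilon/2$. The induction hypothesis and Lemma \ref{local} provide a bilipschitz embedding $g:V_{j-1}\to H_2$ and uniformly bilipschitz embeddings $g_a:\overline B(a,5)\to H_2$, $a\in S_j$, all with error at most $\delta/2$. Put
$$W=N_{\rho_j}(S_1\cup\dots\cup S_{j-1}),\qquad Z_a=W\cap B(a,3).$$
Then $N_r(Z_a)\subset V_{j-1}\cap B(a,4)$.

We first correct $g_a$ so that it agrees with $g$ on $Z_a$. The map $F^{-1}\circ g_a$ moves points by less than $1/2$. So the geodesic homotopy from the inclusion to this map keeps the sphere $\partial B(a,5)$ outside $B(a,9/2)$. By degree, the image of $F^{-1}\circ g_a$ contains $B(a,9/2)$, which in turn contains $F^{-1}(g(N_r(Z_a)))$. Hence the maps
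$$k_a=g_a^{-1}\circ g:N_r(Z_a)\to H_1$$
are defined. They are uniformly bilipschitz, and $g_a\circ k_a=g$ implies
$$d(k_a,\id)\le\err(g_a)+\err(g)\le\delta.$$
Let $\hat k_a$ be given by Lemma \ref{extend}. The embeddings
$$G_a=g_a\circ\hat k_a:B(a,3)\to H_2$$
are uniformly bilipschitz, $G_a=g$ on $Z_a$, and $\err(G_a)\le\delta/2+\epsilon/2\le\epsilon$.

The set $V_j$ is the union of $W$ and the disjoint balls $B(a,\rho_j)$, $a\in S_j$. Define $G=g$ on $W$ and $G=G_a$ on $B(a,\rho_j)$. These definitions are consistent, and $\err(G)\le\epsilon$. Since $B(a,3)$ misses $B(b,\rho_j)$ for distinct $a,b\in S_j$, we have $G=G_a$ on all of $V_j\cap B(a,3)$.

It remains to bound $d(G(x),G(y))/d(x,y)$ above and below by positive constants, for distinct $x,y\in V_j$. If $d(x,y)<1$, then $x$ and $y$ both lie in $W$, or both lie in one ball $B(a,3)$ with $a\in S_j$. So the bounds for $g$ or for $G_a$ apply. If $d(x,y)\ge1$, then $\err(G)\le1/4$ shows that the distance between $F^{-1}(G(x))$ and $F^{-1}(G(y))$ lies between $\frac12d(x,y)$ and $\frac32d(x,y)$. On pairs of points at distance $\ge1/2$ the map $F$ satisfies a bilipschitz estimate, because it is a quasiisometry and $F^{-1}$ is uniformly continuous. This gives the bounds in the second case.
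\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Proposition \ref{glue} with $j=m$ gives a bilipschitz embedding $G:H_1\to H_2$ with $\err(G)\le1/4$. Its image is open by invariance of domain, and closed because $H_1$ is complete. So $G$ is onto. Since $F$ is a quasiisometry and $\err(G)$ is finite, $d(F,G)<\infty$. Together with $d(f,F)<\infty$ this proves the theorem.\qed

\medskip
\noindent{\bf Proof of Corollary \ref{ch}.}
We argue as in \cite{X}. The Carnot metric is bilipschitz equivalent to a visual metric on $\partial B^n_\C$, and the sphere is connected. So by \cite{BS} the given map is the boundary map of a quasiisometry $f$ of $B^n_\C$. The homeomorphism $G$ of Theorem \ref{main} has the same boundary map as $f$.\qed

\section{Open questions}\label{s6}

Theorem \ref{main} settles the negatively pinched case of the following question from \cite{X}.

\begin{question}
Does the conclusion of Theorem \ref{main} hold for Hadamard $n$-manifolds, $n\ne4$, whose curvature is only assumed to be nonpositive and bounded below?
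\end{question}

Lemmas \ref{local} and \ref{extend} and Proposition \ref{glue} do not need the curvature to be negative. So it would suffice to find, at finite distance from $f$, a uniformly continuous homeomorphism with uniformly continuous inverse. Our construction of such a map depends on the stability of quasigeodesics, which fails in this generality.

The second question concerns the method. Except in the case $n=4$ of Lemma \ref{limit}, the passage from $F$ to $G$ ignores the fact that $F$ preserves vertical lines.

\begin{question}
Can this special form of $F$ be used to prove Theorem \ref{main} without Theorems \ref{approx} and \ref{deform}?
\end{question}

\end{document}
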